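\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HY}{\mathrm{HY}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lft}{^{\mathrm L}}
\newcommand{\rgt}{^{\mathrm R}}
\newcommand{\ov}{\overline}

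\title[An action of $\SL_2$ on the Hecke category]{Tautological classes and an action of $\SL_2$ on the Hecke category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\SL_2(\C)$ acts by monoidal autoequivalences on the $y$-ified Hecke category of an arbitrary Coxeter group, finite or not. The action fixes all Rouquier complexes, a unipotent subgroup acts through the tautological class of Gorsky, Hogancamp and Mellit, and the Weyl element is a Koszul self-duality. In type $A$ the action induces the symmetry of Khovanov--Rozansky homology.
\end{abstract}

\maketitle

\section{Introduction}

In 2021 Gorsky, Hogancamp and Mellit \cite{GHM} found a hidden symmetry of the $y$-ified triply graded homology $\HY(L)$ of a link \cite{GH}. They built an operator $F_2$, modeled on a tautological $2$-form on character varieties, and proved the following.

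\begin{theorem}[\cite{GHM}]\label{thm:GHM}
For every link $L$ and every $j\ge 0$, the operator $F_2^{\,j}$ maps the part of $\HY(L)$ of quantum degree $-2j$ isomorphically onto the part of quantum degree $2j$. Hence $F_2$ and the quantum grading extend to an action of $\mathfrak{sl}_2$.
\end{theorem}

This implies the symmetry conjectured by Dunfield, Gukov and Rasmussen \cite{DGR}. However, only the Borel half of the action is local. The operator $F_2$ is defined on the Rouquier complex of a braid, whereas the opposite generator appears only after one closes the braid and takes homology. So the theorem does not say what the symmetry does to a Soergel bimodule, or to the cone of a map between two braids.

There are two reasons to expect that it acts on such objects. In the description of link homology by sheaves on the Hilbert scheme of $\C^2$ \cite{GNR,OR1,OR2}, the symmetry comes from linear automorphisms of the plane, and these act on the category of sheaves. On the other hand, Galashin and Lam \cite{GL} derived a special case of the symmetry from Koszul duality. That is an equivalence of categories \cite{BGS,BY,AMRW}, and it exists for all Coxeter groups \cite{RV}; see also \cite{Mak,BT}. But Koszul duality is a single functor, and most Coxeter groups have neither a Hilbert scheme nor a flag variety.

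In this paper we show that the whole group $\SL_2$ acts on the Hecke category of every Coxeter group. Let $(W,S)$ be a Coxeter system of finite rank with reflection representation $V$. Its \emph{$y$-ified Hecke category} $\CY=\bigoplus_{w\in W}\CY_w$ is the monoidal triangulated category generated by the $y$-ified Rouquier complexes $T_\beta$. Of the quantum degree $q$ and the cohomological degree $t$, the objects of $\CY$ remember $q+2t$ and the parity of $t$. Precise definitions are in Sections \ref{sec:fact} and \ref{sec:rouquier}.

\begin{theorem}\label{thm:main}
For every Coxeter system of finite rank, the group $\SL_2(\C)$ acts on $\CY$ by exact monoidal autoequivalences $\Phi_g$. The action preserves each $\CY_w$, comes from a strict action on a dg enhancement, and has the following properties.
\begin{itemize}
\item[(a)] Every Rouquier complex is fixed.
\item[(b)] The cohomology of $\Hom(T_\gamma,T_\beta)$ is a rational representation. The diagonal torus defines its quantum grading, and the upper unipotent subgroup is generated by the tautological operator $F$.
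\item[(c)] The algebra $\End(\one)=\C[x_1,\dots,x_n,y_1,\dots,y_n]$ is the representation $\Sym(V\otimes\C^2)$.
\end{itemize}
\end{theorem}

The key idea is to work with families of objects over $\mathbb P^1$. The grading and $F$ give an action of a Borel subgroup, so they spread $\CY$ out to a family of categories over the flag variety of $\SL_2$. The group acts on the global sections of this family for trivial reasons. We show that every object of $\CY$ extends uniquely to a section built from Rouquier complexes. This is a categorical use of the classical fact that restriction to a Borel subgroup is fully faithful on derived categories \cite{CPSK}.

\subsection{The tautological operator}

An object of $\CY$ is a matrix factorization whose terms are Soergel bimodules and whose differential $D$ depends on variables $y_i$. The tautological operator has the form
\[
F=\tfrac12\sum_i (x_i+x_i')\frac{\partial}{\partial y_i}+u,
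\]
and on a tensor product $XY$ we put
\[
u_{XY}=u_X+u_Y+\tfrac12\sum_i\frac{\partial D_X}{\partial y_i}\,\frac{\partial D_Y}{\partial y_i}.
\]
For $W=S_n$ and $D$ linear in $y$ these formulas are due to \cite{GHM}, where $F_2=2F$. We need them for arbitrary $D$, and we show that $F$ is a derivation of the tensor product of morphisms up to homotopy (Lemma \ref{lem:leibniz}).

\subsection{Basic objects and hard Lefschetz}

The construction requires the following.

\begin{theorem}\label{thm:lefschetz}
Let $\beta,\gamma$ be words in the generators of the Artin group of $W$ and their inverses, with the same image in $W$. Then $F$ has the hard Lefschetz property on the cohomology of $\Hom(T_\gamma,T_\beta)$.
\end{theorem}

This is an algebraic counterpart of the curious hard Lefschetz theorems for character varieties \cite{Mel,Su}. We follow the strategy of \cite{Mel,GHM} and use the skein relation to reduce to products of Koszul complexes. In \cite{GHM} these basic objects are classified by surfaces, which is special to $S_n$. We replace the classification by a short argument about reflections (Lemma \ref{lem:nondeg}). Corollary \ref{cor:DGR} gives a consequence for ordinary Rouquier complexes, with no variables $y_i$.

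\subsection{Koszul duality}

Let $\CY^{\gr}$ be the version of $\CY$ which remembers both $q$ and $t$, as in \cite{GH}. Let $\langle 1\rangle$ be the functor which raises $q$ by $2$ and lowers $t$ by $1$.

\begin{theorem}\label{thm:koszul}
The Weyl element induces an exact monoidal autoequivalence $\kappa$ of $\CY^{\gr}$ such that
\[
\kappa(T_\beta)\cong T_\beta,\qquad \kappa(M\langle 1\rangle)\cong\kappa(M)\langle -1\rangle,\qquad \kappa(x_i)=y_i,\qquad\kappa(y_i)=-x_i .
\]
\end{theorem}

These are the formal properties of Koszul duality. After forgetting $q$, the functor $\kappa$ belongs to a connected group of autoequivalences. Thus every object is joined to its dual by an algebraic family. For the Soergel generator $B_s$ this family is a projective line of pairwise non-isomorphic objects (Proposition \ref{prop:line}).

\subsection{Action in link homology}

For $W=S_n$ the action of Theorem \ref{thm:GHM} is induced by ours, and the symmetry extends from braids to arbitrary objects.

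\begin{corollary}\label{cor:links}
Let $W=S_n$ and $V=\C^n$. There are isomorphisms $\HY(M)\cong \HY(\Phi_gM)$, natural in $M\in\CY_1$ and multiplicative in $g$. For Rouquier complexes of pure braids they integrate the action of $\mathfrak{sl}_2$ from Theorem \ref{thm:GHM}, normalized by $F=F_2/2$.
\end{corollary}

Up to a shift, the homology of every link is $\HY(M)$ for some $M\in\CY_1$; see Remark \ref{rem:all links}.

\begin{remark}
We work in characteristic zero. Compatibility with the tensor product is proved in the homotopy category, and higher coherences are not discussed. We do not identify $\kappa$ with the functors of \cite{BY,AMRW,RV}, which act on different versions of the Hecke category. Higher Hochschild cohomology appears only in Corollary \ref{cor:links}, and this is the only place where Theorem \ref{thm:GHM} is used.
\end{remark}

\subsection{Structure of the paper}

Section \ref{sec:homotopy} treats Lefschetz complexes and their induction to $\SL_2$. In Section \ref{sec:fact} we define factorizations, the operator $F$ and the tensor product. Section \ref{sec:rouquier} introduces Rouquier and Koszul complexes and the relations between them. Theorem \ref{thm:lefschetz} is proved in Section \ref{sec:lefschetz}. In Section \ref{sec:action} we construct the action and prove the remaining results.

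\section{Homotopy theory}\label{sec:homotopy}

\subsection{Basic definitions}

All vector spaces are over $\C$. They carry a $\Z$-grading $\deg$ and an independent parity, and only the parity enters the sign rule. Brackets are supercommutators. The differential of a complex is odd and has $\deg=2$. A \emph{shift} is the tensor product with a one-dimensional graded super vector space. The shift $[1]$ lowers $\deg$ by $2$ and changes the parity.

\begin{definition}
An \emph{$F$-complex} is a complex $M$ with a second grading $M=\bigoplus_j M_j$, called $q$ and preserved by the differential, and an even chain map $F\colon M\to M$ with $\deg F=0$ and $q(F)=4$. Shifts do not change $q$.
\end{definition}

The usual cohomological degree is $t=(\deg-q)/2$.

Let $G=\SL_2(\C)$. We regard a rational representation of $G$ as an $F$-complex with zero differential, in which $F=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $q$ is twice the weight of the diagonal torus.

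\begin{definition}
An $F$-complex $M$ which is finite-dimensional in each $\deg$ is \emph{Lefschetz} if $H(M)_j=0$ for odd $j$ and $F^j\colon H(M)_{-2j}\to H(M)_{2j}$ is bijective for all $j\ge0$.
\end{definition}

Equivalently, all graded Jordan blocks of $F$ on $H(M)$ are centered at $q=0$. In that case $q$ and $F$ extend uniquely to a rational action of $G$ on $H(M)$. Shifts of Lefschetz complexes are Lefschetz.

\begin{lemma}\label{lem:five}
If two terms of a short exact sequence of $F$-complexes are Lefschetz, so is the third.
\end{lemma}

\begin{proof}
The long exact sequence preserves $q$ and commutes with $F$. Apply the five lemma to $F^j$.
\end{proof}

\subsection{Induction}

Let $\CO=\C[G]$, placed in even parity and in $\deg=0$. The action $(h\phi)(g)=\phi(gh)$ makes $\CO$ an $F$-complex, on which $F$ is a derivation. This structure commutes with the left translations $(\lambda_h\phi)(g)=\phi(h^{-1}g)$.

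Let $\nu$ be an odd variable with $\deg\nu=2$. For an $F$-complex $N$ put
\[
I(N)=N_0\oplus\nu N_4,\qquad d(m+\nu m')=dm+\nu(Fm-dm').
\]
The functor $I$ is exact. We view elements of $M\otimes\CO$ as functions $G\to M$.

\begin{lemma}\label{lem:ind}
If $M$ is Lefschetz, then the map
\[
\ev\colon I(M\otimes\CO)\to M,\qquad m+\nu m'\mapsto m(1)
\]
is a quasi-isomorphism. It takes the action $\lambda$ to the action of $G$ on $H(M)$.
\end{lemma}

\begin{proof}
The space $N=H(M\otimes\CO)=H(M)\otimes\CO$ is a rational representation of $G$. Hence $F\colon N_0\to N_4$ is surjective, with kernel $N^G$. The long exact sequence of the subcomplex $\nu(M\otimes\CO)_4$ now identifies the cohomology of $I(M\otimes\CO)$ with $N^G$. The latter consists of the functions $g\mapsto g^{-1}m$ with $m\in H(M)$. Such a function has value $m$ at $1$, and $\lambda_h$ replaces $m$ by $hm$.
\end{proof}

\section{Factorizations}\label{sec:fact}

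\subsection{Soergel bimodules}

Fix a Coxeter system $(W,S)$ with $S$ finite. Let $V$ be a finite-dimensional vector space with a nondegenerate symmetric bilinear form and linearly independent vectors $\alpha_s$, $s\in S$, such that $(\alpha_s,\alpha_{s'})=-2\cos(\pi/m_{ss'})$. The group $W$ acts by $s(a)=a-(a,\alpha_s)\alpha_s$. We take $V$ reflection faithful, which is possible by \cite[Proposition 2.1]{Soe}. Every reflection in $W$ has a root $\alpha$ with $(\alpha,\alpha)=2$, unique up to sign.

Let $R=\Sym(V)$, with $V$ in degree $2$, and let $(1)$ lower degrees by one. Soergel bimodules are the direct summands of finite sums of graded shifts of tensor products of the bimodules $B_s=R\otimes_{R^s}R(1)$. For $a\in V$ we write $a\lft$ and $a\rgt$ for left and right multiplication by $a$.

Choose an orthonormal basis $e_1,\dots,e_n$ of $V$ and even variables $y_1,\dots,y_n$ with $\deg y_i=2$ and $q(y_i)=-2$. We put $y=\sum y_ie_i$ and $\partial_i=\partial/\partial y_i$.

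\subsection{$y$-ification}

Below $A$ is either $\C$ or $\CO$, and $F_A$ is the derivation $F$ of $A$, which is zero for $A=\C$. For a given $w\in W$ we write
\[
x_i=e_i\lft,\qquad x_i'=(w^{-1}e_i)\rgt .
\]

\begin{definition}
A \emph{$w$-factorization over $A$} is a Soergel bimodule $X=X^{\mathrm{even}}\oplus X^{\mathrm{odd}}$, whose grading is $\deg$, with an odd element $D\in\End_{R\text{-}R}(X)\otimes A[y]$ such that
\begin{equation}\label{eq:curvature}
\deg D=2,\qquad D^2=\sum_i y_i(x_i-x_i').
\end{equation}
For two $w$-factorizations, $\Hom(X,Y)$ is the complex $\Hom_{R\text{-}R}(X,Y)\otimes A[y]$ with differential $[D,-]$. Here bimodule maps of all degrees are allowed.
\end{definition}

Let $\MF_w$ be the triangulated category of $w$-factorizations over $\C$, whose morphisms are the even cohomology classes with $\deg=0$. We put $\xi_i=\partial_iD$. Differentiating \eqref{eq:curvature} gives
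\begin{equation}\label{eq:dxi}
[D,\xi_i]=x_i-x_i'.
\end{equation}

Let $A=\C$. Setting $y=0$ turns $X$ into a complex $\ov X$. The complex $\Hom(X,Y)$ is finite-dimensional in each $\deg$, so the filtration by powers of $y$ gives a convergent spectral sequence
\begin{equation}\label{eq:ss}
H\big(\Hom(\ov X,\ov Y)\big)\otimes\C[y]\ \Longrightarrow\ H\big(\Hom(X,Y)\big).
\end{equation}

A \emph{$q$-grading} on a factorization is a decomposition $X=\bigoplus_cX^c$ of super bimodules, with $q=\deg-c$ on $X^c$, such that $q(D)=0$. When $A=\C$, $t$ is integral and the parity is that of $t$, we recover the $y$-ifications of \cite{GH}.

\begin{definition}
An \emph{equivariant factorization} is a $q$-graded factorization with an even element $u\in\End_{R\text{-}R}(X)\otimes A[y]$, with $\deg u=0$ and $q(u)=4$, such that the operator
\[
F_X=\tfrac12\sum_i(x_i+x_i')\partial_i+F_A+u
\]
on $X\otimes A[y]$ commutes with $D$. In other words,
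\begin{equation}\label{eq:du}
[D,u]=\tfrac12\sum_i(x_i+x_i')\xi_i+F_A(D).
\end{equation}
\end{definition}

If $X$ and $Y$ are equivariant $w$-factorizations, then $\Hom(X,Y)$ is an $F$-complex, with
\[
F(f)=F_Yf-fF_X=\tfrac12\sum_i(x_i+x_i')\partial_if+F_A(f)+u_Yf-fu_X .
\]
Clearly $F$ is a derivation of composition.

\subsection{Tensor product}

Let $X$ be a $v$-factorization and $Y$ a $w$-factorization. On $XY=X\otimes_RY$ an operator $f(y)$ on $X$ acts as $f(y)\otimes1$, and an operator $g(y)$ on $Y$ acts as $1\otimes g(v^{-1}y)$. With this convention we put
\[
D=D_X+D_Y,\qquad \xi_i^X=\partial_iD_X,\qquad \xi_i^Y=\partial_iD_Y .
\]
Let $x_i$, $x_i'$, $x_i''$ denote multiplication by $e_i$ on the left, by $v^{-1}e_i$ in the middle, and by $w^{-1}v^{-1}e_i$ on the right. Then
\begin{equation}\label{eq:dxi product}
D^2=\sum_iy_i(x_i-x_i''),\qquad [D,\xi_i^X]=x_i-x_i',\qquad [D,\xi_i^Y]=x_i'-x_i''.
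\end{equation}
So $XY$ is a $vw$-factorization, and $\bigoplus_w\MF_w$ is a monoidal category. Its unit is $\one=R$ with $D=0$, which is equivariant with $u=0$.

\begin{lemma}\label{lem:product}
If $X$ and $Y$ are equivariant, then so is $XY$, with
\[
u=u_X+u_Y+\tfrac12\sum_i\xi_i^X\xi_i^Y .
\]
For a product of several factors, any bracketing gives
\begin{equation}\label{eq:many}
u=\sum_ju^{(j)}+\tfrac12\sum_{j<k}\sum_i\xi_i^{(j)}\xi_i^{(k)}.
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{eq:du} does not depend on the orthonormal basis. For $Y$ we write it in the basis $v^{-1}e_i$. By \eqref{eq:dxi product}, the operator $[D,u]-F_A(D)$ equals
\[
\tfrac12\sum_i\Big((x_i+x_i')\xi_i^X+(x_i'+x_i'')\xi_i^Y+(x_i-x_i')\xi_i^Y-(x_i'-x_i'')\xi_i^X\Big).
\]
This is $\frac12\sum_i(x_i+x_i'')(\xi_i^X+\xi_i^Y)$, as required. Formula \eqref{eq:many} follows from $\xi_i=\xi_i^X+\xi_i^Y$.
\end{proof}

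\begin{lemma}\label{lem:leibniz}
For closed morphisms $f$ and $g$ between equivariant factorizations, $F(f\otimes g)$ is homotopic to $F(f)\otimes g+f\otimes F(g)$.
\end{lemma}

\begin{proof}
Since $F$ is a derivation of composition, it suffices to treat $f\otimes1$ and $1\otimes g$. Differentiating $[D,f]=0$ gives $[\xi_i^X,f]=-[D,\partial_if]$. Hence
\[
[\xi_i^X\xi_i^Y,f]=-\xi_i^Y[\xi_i^X,f]=\xi_i^Y[D,\partial_if],
\]
and by \eqref{eq:dxi product}
\begin{align*}
F(f\otimes1)-F(f)\otimes1&=\tfrac12\sum_i\Big((x_i''-x_i')\partial_if+\xi_i^Y[D,\partial_if]\Big)\\
&=-\tfrac12\Big[D,\sum_i\xi_i^Y\partial_if\Big].
\end{align*}
In the same way
\begin{align*}
F(1\otimes g)-1\otimes F(g)&=\tfrac12\sum_i\Big((x_i-x_i')\partial_ig-\xi_i^X[D,\partial_ig]\Big)\\
&=\tfrac12\Big[D,\sum_i\xi_i^X\partial_ig\Big].\qedhere
\end{align*}
\end{proof}

Let $f$ be a closed even map of equivariant factorizations over $\C$, with $\deg f=q(f)=0$. We call $f$ an \emph{equivalence} if it is invertible up to homotopy and $F(f)$ is null-homotopic. Equivalences induce $F$-linear isomorphisms on the cohomology of $\Hom$ complexes. By Lemma \ref{lem:leibniz} they are stable under tensor products.

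We call $f$ \emph{strict} if it does not depend on $y$ and commutes with $u$. A strict map commutes with all $\xi_i$, so strict maps are also stable under tensor products. They satisfy $F(f)=0$.

\section{Rouquier complexes and Koszul complexes}\label{sec:rouquier}

In this section and the next, $A=\C$.

\subsection{Rouquier complexes}

For $s\in S$ and $\alpha=\alpha_s$, consider the bimodule maps
\[
b\colon B_s\to R(1),\quad 1\otimes1\mapsto1,\qquad b^*\colon R(-1)\to B_s,\quad 1\mapsto\tfrac12(\alpha\otimes1+1\otimes\alpha).
\]
We have $bb^*=\alpha$ and $b^*b=\frac12(\alpha\lft+\alpha\rgt)$. For $a\in V$, the operator $a\lft-(sa)\rgt$ equals $(a,\alpha)\,bb^*$ on $R$ and $(a,\alpha)\,b^*b$ on $B_s$. So the following are $q$-graded $s$-factorizations:
\[
T_s=\Big[\,\underline{B_s}\underset{(y,\alpha)b^*}{\overset{b}{\rightleftarrows}}R(1)\Big],\qquad
T_s^{-1}=\Big[R(-1)\underset{(y,\alpha)b}{\overset{b^*}{\rightleftarrows}}\underline{B_s}\,\Big].
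\]
In such diagrams the displayed grading of the bimodules is $q$. The underlined term has $t=0$, the degree $t$ increases to the right, and the parity is that of $t$.

Both are equivariant with $u=0$. Indeed, the right side of \eqref{eq:du} is $\frac12(\alpha\lft-\alpha\rgt)$ composed with $b^*$ or $b$, and $\alpha\lft-\alpha\rgt$ vanishes on $R$.

For a word $\beta$ in the letters $s^{\pm1}$ let $T_\beta$ be the corresponding tensor product, which is equivariant by Lemma \ref{lem:product}. For $v\in W$ fix a reduced expression $v=s_1\cdots s_k$ and put $\nabla_v=T_{s_1}^{-1}\cdots T_{s_k}^{-1}$.

\begin{definition}
The category $\CY_w$ is the full triangulated subcategory of $\MF_w$ generated by all shifts of the $T_\beta$, where $\beta$ has image $w$ in $W$. The category $\CY^{\gr}_w$ is generated in the same way by the objects $T_\beta\langle k\rangle$, $k\in\Z$, inside the homotopy category of $q$-graded factorizations and maps with $q=0$. Here $\langle1\rangle$ raises $q$ by $2$, preserves $\deg$ and changes the parity.
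\end{definition}

We use two known facts about the ordinary Rouquier complexes $\ov T_\beta$.
\begin{itemize}
\item[(R1)] If $\beta$ and $\gamma$ represent the same element of the Artin group, then $\ov T_\beta$ and $\ov T_\gamma$ are homotopy equivalent \cite{Rou}. In particular $\ov T_\beta$ is invertible, so the cohomology of $\Hom(\ov T_\gamma,\ov T_\beta)$ is a free $R$-module generated by this homotopy equivalence.
\item[(R2)] If $v\ne1$, then $\Hom(R,\ov\nabla_v)$ is acyclic. This is a special case of the orthogonality of standard and costandard complexes \cite[Theorem 1.1]{LW}.
\end{itemize}

\begin{lemma}\label{lem:rigid}
If $\beta$ and $\gamma$ represent the same element of the Artin group, there is an equivalence $T_\gamma\to T_\beta$.
\end{lemma}

\begin{proof}
By (R1), the left side of \eqref{eq:ss} is $R\otimes\C[y]$. It is even, so the spectral sequence degenerates. Thus the part of $H(\Hom(T_\gamma,T_\beta))$ with $\deg=0$ is spanned by one class $f$, which has $q=0$ and lifts the homotopy equivalence. The same holds for any two of the words $\beta,\gamma$ in either order, so $f$ is invertible. The class $F(f)$ has $\deg=0$ and $q=4$, so it vanishes.
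\end{proof}

\subsection{Koszul complexes}

For a reflection $r\in W$ with root $\alpha$, let
\[
K_r=\Big[R(-1)\underset{(y,\alpha)}{\overset{\alpha}{\rightleftarrows}}\underline{R(1)}\,\Big].
\]
Equivalently, $K_r=R(1)\otimes\Lambda[\eta]$ with $D=\alpha\,\partial_\eta+(y,\alpha)\eta$, where $\eta$ is odd, $q(\eta)=2$ and $\deg\eta=0$. It is an equivariant $r$-factorization with $u=0$. The next two lemmas extend relations proved for $S_n$ in \cite{GHM}.

\begin{lemma}\label{lem:skein}
There is a contractible equivariant $s$-factorization $Z$ and a sequence of strict maps
\[
0\to T_s^{-1}\to K_s\oplus Z\to T_s[1]\to0
\]
which is split exact as a sequence of bimodules.
\end{lemma}

\begin{proof}
Take
\[
Z=\Big[B_s\underset{(y,\alpha)b^*b}{\overset{1}{\rightleftarrows}}\underline{B_s}\,\Big],\qquad u=0.
\]
All four objects lie in $t=-1,0$, and we list the components of each map in this order. Let
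\[
T_s^{-1}\xrightarrow{(1,\,b)}K_s\xrightarrow{(b^*,\,1)}T_s[1],\qquad
T_s^{-1}\xrightarrow{(b^*,\,1)}Z\xrightarrow{(-1,\,-b)}T_s[1],
\]
where $T_s[1]$ is written with the same arrows as $T_s$. These maps commute with $D$ because $bb^*=\alpha$, and the two composites add up to zero. Thanks to the identity components, the sequence is split exact for $t=-1$ and for $t=0$.
\end{proof}

\begin{lemma}\label{lem:commute}
Let $\beta$ have image $w$ in $W$ and let $r$ be a reflection. There is a strict isomorphism $K_rT_\beta\cong T_\beta K_{w^{-1}rw}$.
\end{lemma}

\begin{proof}
Let $D$, $\xi_i$, $u$ be the operators of $T_\beta$, let $\alpha$ be the root of $r$, and put $\xi=\sum_i(\alpha,e_i)\xi_i$. The differential $D$ has degree at most one in $y$. The $\xi_i$ are linear combinations of the backward arrows of the factors, which square to zero and anticommute. By \eqref{eq:many}, $u$ is a quadratic expression in the same arrows. So $\xi^2=0$ and $[\xi,u]=0$.

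Both products have underlying bimodule $T_\beta\otimes\Lambda[\eta](1)$. Since $ry=y-(y,\alpha)\alpha$ and $r\alpha=-\alpha$, their structure maps are
\begin{align*}
K_rT_\beta&:\quad D+\alpha\lft\partial_\eta+(y,\alpha)(\eta-\xi),&&u-\tfrac12\eta\xi,\\
T_\beta K_{w^{-1}rw}&:\quad D+(w^{-1}\alpha)\rgt\partial_\eta+(y,\alpha)\eta,&&u+\tfrac12\xi\eta .
\end{align*}
Conjugation by $1+\xi\partial_\eta$ fixes $\xi$, $u$ and $\partial_\eta$, and sends $\eta$ to $\eta+\xi$. By \eqref{eq:dxi} it sends $D$ to $D-\big(\alpha\lft-(w^{-1}\alpha)\rgt\big)\partial_\eta$. So it takes the first line to the second.
\end{proof}

\section{Hard Lefschetz}\label{sec:lefschetz}

\subsection{Basic objects}

A \emph{basic object} is a product $K=K_{r_1}\cdots K_{r_m}$, possibly empty. Let $\alpha_j$ be the root of $r_j$, and put
\[
p_j=r_1\cdots r_j,\qquad\theta_j=p_{j-1}(\alpha_j).
\]
Then $K=R(m)\otimes\Lambda[\eta_1,\dots,\eta_m]$, and by \eqref{eq:many}
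\begin{equation}\label{eq:basic}
D=\sum_j\big(\alpha_j\partial_{\eta_j}+(y,\theta_j)\eta_j\big),\qquad u=\tfrac12\sum_{j<k}(\theta_j,\theta_k)\,\eta_j\eta_k .
\end{equation}
The following lemma is a variant of Coxeter's computation of a product of reflections from its Gram matrix \cite{Cox}.

\begin{lemma}\label{lem:nondeg}
If $r_1\cdots r_m=1$, then the $2$-form $u$ in \eqref{eq:basic} is nondegenerate.
\end{lemma}

\begin{proof}
Let $(c_1,\dots,c_m)$ lie in its kernel. This means that
\[
\sum_{k>j}c_k(\theta_j,\theta_k)=\sum_{k<j}c_k(\theta_j,\theta_k)\qquad\text{for all }j.
\]
For $0\le j\le m$ put $a_j=\sum_{k>j}c_k\theta_k-\sum_{k\le j}c_k\theta_k$. The displayed equation says that $(a_{j-1},\theta_j)=2c_j$. So the reflection in $\theta_j$, which is $p_jp_{j-1}^{-1}$, sends $a_{j-1}$ to $a_{j-1}-2c_j\theta_j=a_j$. Hence $a_j=p_j(a_0)$ for all $j$. But $a_m=-a_0$ and $p_m=1$, so $a_0=0$. Then all $a_j$ vanish, and so do all $c_j$.
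\end{proof}

\begin{proposition}\label{prop:basic}
If $r_1\cdots r_m=1$, then $\Hom(\one,K)$ is Lefschetz.
\end{proposition}

\begin{proof}
We have
\[
\Hom(\one,K)=\C[x,y]\otimes\Lambda[\eta_1,\dots,\eta_m](m),\qquad F=\sum_ix_i\partial_i+u .
\]
The first factor is the representation $\Sym(V\otimes\C^2)$ of $G$. By Lemma \ref{lem:nondeg}, a linear change of the $\eta_j$ brings $u$ to the form $\eta_1\eta_2+\dots+\eta_{m-1}\eta_m$. So the second factor is the $(m/2)$-th tensor power of the representation $\C^2\oplus\C\oplus\C$. Therefore $F^j$ is an isomorphism of complexes from the part with $q=-2j$ to the part with $q=2j$, and no odd $q$ occurs.
\end{proof}

\subsection{Reduction to basic objects}

\begin{proposition}\label{prop:reduction}
Let $\beta$ be a word, let $v\in W$, and let $K$ be a basic object such that $T_\beta\nabla_vK$ is a $1$-factorization. Then $\Hom(\one,T_\beta\nabla_vK)$ is Lefschetz.
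\end{proposition}

\begin{proof}
We use induction on the length of $\beta$, for all $v$ and $K$ at once. Suppose $\beta$ is empty. If $v=1$, this is Proposition \ref{prop:basic}. If $v\ne1$, then $\ov\nabla_v\ov K$ is an iterated cone of shifts of $\ov\nabla_v$, so the complex is acyclic by (R2) and \eqref{eq:ss}.

Now let $\beta=\gamma s^{\pm1}$. For an equivariant $s$-factorization $X$ write
\[
N(X)=\Hom(\one,T_\gamma X\nabla_vK).
\]
By Lemma \ref{lem:rigid}, $\nabla_{sv}$ is equivalent to $T_s^{-1}\nabla_v$ if $sv>v$, and to $T_s\nabla_v$ if $sv<v$. So one of $N(T_s^{-1})$ and $N(T_s)$ is Lefschetz by induction. By Lemma \ref{lem:commute} we have $K_s\nabla_vK\cong\nabla_vK_{v^{-1}sv}K$, so $N(K_s)$ is also Lefschetz by induction. Lemma \ref{lem:skein} gives an exact sequence of $F$-complexes
\[
0\to N(T_s^{-1})\to N(K_s)\oplus N(Z)\to N(T_s)[1]\to0,
\]
in which $N(Z)$ is acyclic. By Lemma \ref{lem:five}, both $N(T_s^{-1})$ and $N(T_s)$ are Lefschetz.
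\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lefschetz}]
By Lemma \ref{lem:rigid}, $T_{\gamma^{-1}}$ is invertible and there is an equivalence $\iota\colon\one\to T_{\gamma^{-1}}T_\gamma$. So the map
\[
\Hom(T_\gamma,T_\beta)\to\Hom(\one,T_{\gamma^{-1}}T_\beta),\qquad f\mapsto(1\otimes f)\iota
\]
is a quasi-isomorphism. It preserves $q$, and by Lemma \ref{lem:leibniz} it commutes with $F$ on cohomology. The target is Lefschetz by Proposition \ref{prop:reduction}.
\end{proof}

\subsection{Removing the variables $y_i$}

Let $\Gamma=\HH^k$ be Hochschild cohomology, applied to each term of a factorization. For $k=0$ this is $\Hom(R,-)$. The left and right actions of $R$ on $\Gamma(X)$ agree.

\begin{lemma}\label{lem:close}
Let $X$ be a $q$-graded $w$-factorization. Suppose that $w^{-1}=r_1\cdots r_m$, where the roots of the $r_j$ are linearly independent, and let $K=K_{r_1}\cdots K_{r_m}$. Put $z_j=(w^{-1}y,\theta_j)$. There is a quasi-isomorphism
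\[
\Gamma(XK)\to\Gamma(X)/(z_1,\dots,z_m)
\]
which lowers $q$ by $m$ and raises $t$ by $m$.
\end{lemma}

\begin{proof}
The linear forms $z_j$ are independent, because the $\theta_j$ differ from the $\alpha_j$ by a triangular substitution. Their common zeros are fixed by $w$, so the target is a complex. The map takes the coefficient of $\eta_1\cdots\eta_m$ modulo the $z_j$.

Filter the source by the order of vanishing along $z=0$ minus the number of factors $\eta_j$. This filtration is finite in each $\deg$. By \eqref{eq:basic}, the associated graded complex is the tensor product of the target with $\C[z]\otimes\Lambda[\eta]$, which has differential $\sum z_j\eta_j$. The cohomology of this Koszul complex is spanned by $\eta_1\cdots\eta_m$.
\end{proof}

This gives the analogue, for any Coxeter group, of the symmetry of \cite{DGR} in Hochschild degree zero.

\begin{corollary}\label{cor:DGR}
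Suppose that the image of $\beta$ in $W$ is a product of $n=\dim V$ reflections with linearly independent roots. Let $h(q,t)$ be the bigraded dimension of the cohomology of $\Hom(R,\ov T_\beta)$. Then for all $j\ge0$ and all $t$,
\[
h(-n-2j-4,\,t+2)\ \le\ h(-n-2j,\,t)\ =\ h(-n+2j,\,t-2j).
\]
\end{corollary}

\begin{proof}
By Lemma \ref{lem:close}, $\Hom(R,\ov T_\beta)$ is quasi-isomorphic to $\Hom(\one,T_\beta K)$ with $q$ lowered by $n$ and $t$ raised by $n$. Apply Proposition \ref{prop:reduction}.
\end{proof}

\section{The action of $\SL_2$ and symmetry}\label{sec:action}

\subsection{The category of families}

Each $T_\beta$ defines an equivariant factorization $T_\beta\otimes\CO$ over $\CO$, with the same $D$ and $u$.

\begin{definition}
An object of $\CC_w$ is an equivariant $w$-factorization $X$ over $\CO$ with the following property. It has a finite decomposition into bigraded super bimodules for which $D$ and $u$ are block lower triangular, and each diagonal block is a shift of some $T_\beta\otimes\CO$. The complex of morphisms from $X$ to $Y$ is $I(\Hom(X,Y))$. We put $\CC=\bigoplus_w\CC_w$.
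\end{definition}

Morphisms can be viewed as $\nu$-linear maps $X\otimes\CO[y,\nu]\to Y\otimes\CO[y,\nu]$, and their differential is then the supercommutator with $D+\nu F$. So $\CC$ is a dg category. It has cones: the cone of a closed morphism $f_0+\nu f_1$ is $X[1]\oplus Y$, with $f_0$ added to $D$ and $f_1$ added to $u$ as off-diagonal blocks. Hence its homotopy category $H^0\CC$ is triangulated.

The tensor product of two objects of $\CC$ is again in $\CC$. Indeed, the operators $\xi_i$ are block lower triangular along with $D$. So the operators $D$ and $u$ of Lemma \ref{lem:product} are block lower triangular, and their diagonal blocks are the products of the diagonal blocks.

The group $G$ acts on $\CC$ by applying $\lambda_g$ to the coefficients of $D$, of $u$ and of all morphisms. This is well defined because $\lambda_g$ is an algebra automorphism of $\CO$ which commutes with $q$ and $F_\CO$. It is a strict action by dg automorphisms. It fixes every $T_\beta\otimes\CO$ and commutes with the tensor product of objects.

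Finally, there is a dg functor $\ev$ from $\CC$ to factorizations over $\C$. It evaluates all functions at $1\in G$, sets $\nu=0$, and forgets $u$ and $q$. On objects, $\ev(XY)=\ev(X)\,\ev(Y)$.

\begin{proposition}\label{prop:ev}
The functor $\ev$ is a quasi-isomorphism on all complexes of morphisms, and induces an equivalence $H^0\CC\to\CY$.
\end{proposition}

\begin{proof}
For the objects $T_\gamma\otimes\CO$ and $T_\beta\otimes\CO$, the map in question is
\[
I\big(\Hom(T_\gamma,T_\beta)\otimes\CO\big)\to\Hom(T_\gamma,T_\beta).
\]
It is a quasi-isomorphism by Theorem \ref{thm:lefschetz} and Lemma \ref{lem:ind}. For general objects, the blocks give finite filtrations of both complexes, and on the graded pieces we get shifts of these maps. This proves the first claim.

The essential image of a fully faithful exact functor is a triangulated subcategory. Here it contains all shifts of Rouquier complexes, and each of its objects is an iterated cone of such shifts. So it equals $\CY$.
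\end{proof}

\subsection{The monoidal action}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have defined the tensor product on the objects of $H^0\CC$. For morphisms $f,f'$ of $H^0\CC$, Proposition \ref{prop:ev} gives a unique morphism $f\boxtimes f'$ with
\[
\ev(f\boxtimes f')=\ev(f)\otimes\ev(f').
\]
The associativity and unit isomorphisms of bimodules commute with $D$ and $u$ by \eqref{eq:many}. So they are closed morphisms of $\CC$, and they are respected by every $\lambda_g$. Since $\ev$ is faithful, these data make $H^0\CC$ a monoidal category and $\ev$ a monoidal equivalence.

We must check that $\lambda_g$ respects $\boxtimes$. Represent $f$ and $f'$ by closed elements $f_0+\nu f_1$ and $f_0'+\nu f_1'$. Then $f_0$ and $f_0'$ are closed maps of factorizations over $\CO$, and $F(f_0)=[D,f_1]$, $F(f_0')=[D,f_1']$. By Lemma \ref{lem:leibniz} over $\CO$, there is $k$ with $q(k)=4$ and $F(f_0\otimes f_0')=[D,k]$. The element
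\[
f_0\otimes f_0'+\nu k
\]
is closed and evaluates to $\ev(f)\otimes\ev(f')$, so it represents $f\boxtimes f'$. Its translate $\lambda_gf_0\otimes\lambda_gf_0'+\nu\lambda_gk$ is closed and evaluates to $\ev(\lambda_gf)\otimes\ev(\lambda_gf')$. Therefore
\[
\lambda_g(f\boxtimes f')=\lambda_gf\boxtimes\lambda_gf'.
\]

Thus $G$ acts on $H^0\CC$ by exact strict monoidal automorphisms. We transport this action along the monoidal equivalence $\ev$ to obtain the functors $\Phi_g$ on $\CY$. Property (a) holds by construction, and (b) is the second statement of Lemma \ref{lem:ind}. On $\End(\one)=\C[x,y]$ we have $F=\sum x_i\partial_i$, so (c) is a special case of (b).
\end{proof}

\subsection{Koszul duality}

\begin{proof}[Proof of Theorem \ref{thm:koszul}]
Let $q'$ be the grading of $\CO$ by twice the weight of the diagonal torus under $\lambda$. A bihomogeneous function with $q+q'\ne0$ has nonzero weight under conjugation by the torus, so it vanishes at $1$.

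Define $\CC^{\gr}$ in the same way as $\CC$, with the following changes. Each diagonal block is of the form $(T_\beta\otimes\CO)[m]$, with the whole bimodule placed in some degree $q'=2k$ and with its parity changed by $k$. We put $q'(y_i)=0$, and require $D$, $u$ and all morphisms to have $q'=0$.

For $X\in\CC^{\gr}$, the sum $q+q'$ descends to a $q$-grading of $\ev(X)$, and the block above becomes $T_\beta\langle k\rangle[m]$. The quasi-isomorphism of Lemma \ref{lem:ind} takes $q'$ to $q$. So the proofs of Proposition \ref{prop:ev} and Theorem \ref{thm:main} apply with this extra grading, and $\ev\colon H^0\CC^{\gr}\to\CY^{\gr}$ is a monoidal equivalence.

Let $\sigma=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The automorphism $\lambda_\sigma$ of $\CO$ changes the sign of $q'$. So we get an automorphism of $\CC^{\gr}$ by applying $\lambda_\sigma$ to all coefficients and replacing $k$ by $-k$ in every block. It is monoidal on $H^0\CC^{\gr}$ by the argument above, and we define $\kappa$ by transport. The first two properties are clear. The last two follow from Theorem \ref{thm:main}(c).
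\end{proof}

Next we follow a Soergel generator under the action. For $s\in S$ and $\alpha=\alpha_s$, define two even maps $f_\pm\colon T_s^{-1}\to T_s$ by
\[
f_-=\begin{cases}(y,\alpha)&\text{on }B_s,\\ 1&\text{on }R,\end{cases}\qquad
f_+=\begin{cases}\tfrac12(\alpha\lft-\alpha\rgt)&\text{on }B_s,\\ 0&\text{on }R.\end{cases}
\]
They are closed, with $\deg f_\pm=2$ and $q(f_\pm)=\pm2$. We regard them as morphisms to a shift of $T_s$. For a line $\ell\subset\C f_+\oplus\C f_-$, let $B_s^\ell\in\CY_s$ be the cone of a nonzero vector of $\ell$.

\begin{proposition}\label{prop:line}
The classes $f_+,f_-$ span a standard representation of $G$, and $\Phi_g(B_s^\ell)\cong B_s^{g\ell}$. For $\ell=\C f_-$ the object $B_s^\ell$ is the factorization
\[
B_s\underset{(y,\alpha)}{\overset{b^*b}{\rightleftarrows}}B_s,
\]
which resolves $B_s\otimes\C[y]/\big((y,\alpha)\big)$. For $\ell=\C f_+$ its reduction modulo $y$ is the exact complex $R\to B_s\to B_s\to R$. The objects $B_s^\ell$ are pairwise non-isomorphic.
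\end{proposition}

\begin{proof}
The class of $f_-$ is nonzero, since $f_-$ has an invertible component and the differentials have none. We have $F(f_-)=f_+$ and $F(f_+)=0$. In a rational representation, a nonzero vector of weight $-1$ killed by $F^2$ generates a copy of $\C^2$. The formula for $\Phi_g$ now follows from exactness.

Canceling the two copies of $R$ in the cone of $f_-$ gives the first description. The second is the definition of the cone, and the complex is exact because $B_s$ has the single relation $(\alpha\lft-\alpha\rgt)(\alpha\lft+\alpha\rgt)=0$ between $\alpha\lft$ and $\alpha\rgt$.

The reduction of the first object is not exact, so these two objects are not isomorphic. The stabilizer of the isomorphism class of $B_s^\ell$ is thus a proper subgroup of $G$ which contains the Borel subgroup fixing $\ell$. By the Bruhat decomposition it equals this Borel subgroup.
\end{proof}

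\subsection{Link homology}

Let $W=S_n$ and $V=\C^n$. For $M\in\CY_1$, let $\HY(M)$ be the cohomology of $\bigoplus_k\HH^k(M)$. As in \cite{GHM}, we normalize the grading of $\HH^k$ so that $\HH^k(R)$ starts in degree zero.

\begin{proof}[Proof of Corollary \ref{cor:links}]
The functor $\HH^k$ is additive. So $\HH^k(X)$ is an $F$-complex for every $X\in\CC_1$, and $X\mapsto I(\HH^k(X))$ is a dg functor. Evaluation gives a natural map
\[
I(\HH^k(X))\to\HH^k(\ev X).
\]
For a pure braid $\beta$, the complex $\HH^k(T_\beta)$ computes the part of $\HY(\beta)$ of Hochschild degree $k$, and $2F$ is the operator $F_2$ of \cite{GHM}. This complex is Lefschetz by Theorem \ref{thm:GHM}. By Lemma \ref{lem:ind} and the filtration by blocks, the evaluation map is a quasi-isomorphism for every $X$.

The required isomorphisms are induced by
\[
\lambda_g\colon I(\HH^k(X))\to I(\HH^k(\lambda_gX)).
\]
The last claim is the second statement of Lemma \ref{lem:ind}.
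\end{proof}

\begin{remark}\label{rem:all links}
By Lemmas \ref{lem:skein} and \ref{lem:commute}, all basic objects lie in $\CY$. Let $\beta$ be any braid, with permutation $w$, and let $K$ come from a shortest factorization of $w^{-1}$ into transpositions. Then $T_\beta K\in\CY_1$. By Lemma \ref{lem:close}, $\HY(T_\beta K)$ is the $y$-ified homology of the closure of $\beta$, up to a grading shift.
\end{remark}

\end{document}
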